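\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\title{Off-diagonal Ramsey numbers and\\ the minimum number of $k$-cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
In 1962 Erd\H{o}s asked how few $k$-cliques an $n$-vertex graph can have if its independence number is less than $l$. The answer is positive exactly when $n$ is at least the Ramsey number $R(k,l)$. For fixed $k$, Li, Rousseau and Zang proved that $R(k,l)\le(1+o(1))\,l^{k-1}/(\log l)^{k-2}$.

We improve this bound for every $k\ge5$, by a factor of $\lfloor\frac{k-1}{2}\rfloor!\,\lfloor\frac{k-2}{2}\rfloor!$. For all $3\le k\le l^{1/2-\eps}$ we improve the Erd\H{o}s--Szekeres bound by a factor of $(c\log l)^{k-2}$, where $c>0$ depends only on $\eps$. In the same range we show that the minimum density of $k$-cliques in Erd\H{o}s' problem is $\big(\Theta(k\log l/l)\big)^{\binom k2}$, up to a single factor of $\log l$.
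\end{abstract}

\section{Introduction}\label{intro}

The Ramsey number $R(k,l)$ is the least $n$ such that every graph on $n$ vertices contains a clique of size $k$ or an independent set of size $l$. The classical estimate, due to Erd\H{o}s and Szekeres \cite{ES}, is
\begin{equation}\label{eq:ES}
R(k,l)\le\binom{k+l-2}{k-1}\le l^{k-1}.
\end{equation}
Once a clique is guaranteed, one may ask how many there must be. Let $f(n,k,l)$ be the least number of $k$-cliques in an $n$-vertex graph whose independence number is less than $l$. Erd\H{o}s \cite{erdos} introduced this function and suggested that $l-1$ disjoint cliques of equal size are optimal. Nikiforov \cite{nikiforov} showed that this is true for only finitely many pairs $k,l\ge3$.

The limit $c_{k,l}=\lim_{n\to\infty}f(n,k,l)/\binom nk$ is known in a handful of cases. Lorden \cite{lorden} settled the pair $(3,3)$, and Das, Huang, Ma, Naves and Sudakov \cite{DHMNS} used flag algebras to settle $(3,4)$ and $(4,3)$. These and several other small cases were obtained independently by Pikhurko and Vaughan \cite{PV}, and two more were added in \cite{PPSS,BP}. Such computations cannot reach large parameters. In their concluding remarks, Das et al.\ asked what happens as the parameters grow, and called for other methods.

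\medskip

When $l$ is much larger than $k$, the first question is where $f(n,k,l)$ becomes positive. For fixed $k$, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} gained a power of $\log l$ over \eqref{eq:ES}. Their constant was improved by Shearer \cite{shearer83} for $k=3$, and in 2001 by Li, Rousseau and Zang \cite{LRZ} for all fixed $k$, giving
\begin{equation}\label{eq:LRZ}
R(k,l)\le(1+o(1))\frac{l^{k-1}}{(\log l)^{k-2}}.
\end{equation}
The power of $l$ here is correct, by theorems of Kim \cite{kim}, Mattheus and Verstra\"ete \cite{MV} and Brada\v{c} \cite{bradac}. According to the recent preprints \cite{OAI1,chen,LZ}, so is the power of $\log l$.

The dependence on $k$ is less well understood. The bound \eqref{eq:ES} is roughly $l^{k-1}/(k-1)!$, so \eqref{eq:LRZ} gains the logarithms but gives up the factorial. Its right-hand side exceeds the binomial coefficient in \eqref{eq:ES} once $k$ is a large multiple of $\log l$. For such $k$, the improvements on \eqref{eq:ES} that we know of save a factor exponential in $k$; see \cite{CGMS,GNNW} and the survey \cite{morris}.

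Above the Ramsey threshold, Bohman and Mubayi \cite{BM} determined $f(n,k,l)$ for fixed $k$ up to logarithmic factors, and up to a constant when $k=3$. Post \cite{post} sharpened their lower bound, proving in particular that $c_{k,l}=\Omega_k\big((\log l/l)^{\binom k2}/\log l\big)$ for every fixed $k$.

\subsection{Our results}

We show that the logarithms and the factorial can be had together. Our first theorem gives an explicit constant.

\begin{thm}\label{thm:ramsey}
For every $\eps>0$ there are $\delta>0$ and $l_0$ such that, whenever $l\ge l_0$ and $3\le k\le l^{\delta}$,
\[
R(k,l)\le\frac{(1+\eps)^k}{\lfloor\frac{k-1}{2}\rfloor!\,\lfloor\frac{k-2}{2}\rfloor!}\cdot\frac{l^{k-1}}{(\log l)^{k-2}}.
\]
\end{thm}

\noindent This improves \eqref{eq:LRZ} for every $k\ge5$. The leading constant becomes $\frac12$ for $k=5$, $\frac14$ for $k=6$, and $\frac1{576}$ for $k=10$. If $k\to\infty$ and $k=l^{o(1)}$, the theorem improves \eqref{eq:ES} by a factor of $\big((\frac12-o(1))\log l\big)^{k-2}$.

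Our second theorem allows $k$ to be almost as large as $\sqrt l$, and it counts the cliques as well.

\begin{thm}\label{thm:count}
For every $0<\eps<\frac12$ there are $C$ and $l_0$ such that the following holds whenever $l\ge l_0$ and $3\le k\le l^{1/2-\eps}$. We have
\begin{equation}\label{eq:threshold}
R(k,l)\le\left(\frac{C}{\log l}\right)^{k-2}\binom{k+l-2}{k-1}.
\end{equation}
Moreover, if $n$ is at least the right-hand side of \eqref{eq:threshold}, then
\[
\frac1{\log l}\left(\frac{k\log l}{Cl}\right)^{\binom k2}\binom nk\ \le\ f(n,k,l)\ \le\ \left(\frac{Ck\log l}{l}\right)^{\binom k2}\binom nk .
\]
\end{thm}

\noindent The constant $C$ does not depend on $k$. When $k\ge\sqrt{\log\log l}$ it also absorbs the factor $1/\log l$, and so
\[
c_{k,l}^{\,1/\binom k2}=\Theta_\eps\!\left(\frac{k\log l}{l}\right)\qquad\text{for }\sqrt{\log\log l}\le k\le l^{1/2-\eps}.
\]
In this range, then, Erd\H{o}s' problem is solved up to a constant factor per edge of the clique. To that accuracy, a blow-up of a random graph is optimal.

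The gain over \eqref{eq:LRZ} has the following source. A near-extremal $K_k$-free graph has degrees $\Delta\approx l^{k-2}$, and its neighborhoods have density about $1/l$. The classical argument uses this density alone, and finds an independent set of size about $(n/\Delta)\log l$. We use the fact that \emph{every} subset of a neighborhood is sparse, down to size about $\sqrt\Delta$. This turns $\log l$ into $\frac12\log\Delta\approx\frac k2\log l$ at each step of the induction on $k$.

\subsection{Notation and organization}

We write $N(v)$ for the set of neighbors of a vertex $v$, and $\alpha(G)$ for the independence number of $G$. The \emph{density} of a vertex set $U$ spanning $e(U)$ edges is $d(U)=2e(U)/|U|^2$, and the density of a graph is that of its vertex set. We let $\kappa_j(G)$ be the number of ordered $j$-tuples of distinct, pairwise adjacent vertices, which is $j!$ times the number of $j$-cliques. All logarithms are natural.

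Section \ref{sec:construction} gives the construction for the upper bound on $f(n,k,l)$. Section \ref{sec:tools} presents our two tools. We prove Theorem \ref{thm:ramsey} in Section \ref{sec:ramsey} and the rest of Theorem \ref{thm:count} in Section \ref{sec:count}. We end with the limits of the method and some open problems.

\section{Graphs with few cliques}\label{sec:construction}

In a \emph{blow-up} of a graph $F$, each vertex becomes a clique and each edge becomes a complete bipartite graph. Blow-ups of random graphs were used for this problem by Das et al.\ \cite{DHMNS}, and later by Sawin \cite{sawin} and Post \cite{post}. We repeat the calculation in order to record its dependence on $k$.

\begin{prop}\label{prop:upper}
If $l$ is sufficiently large and $3\le k\le\sqrt{l/2}$, then for every $n$,
\[
f(n,k,l)\le4\left(\frac{5k\log l}{l}\right)^{\binom k2}\binom nk .
\]
\end{prop}

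\begin{proof}
Let $m=l^k$ and $p=5k\log l/l$, so that $1/l\le p\le1$. Take $F\sim G(m,p)$. Then
\[
\P(\alpha(F)\ge l)\le m^le^{-p\binom l2}\le l^{-kl}<\tfrac12 .
\]
Let $X(F)$ be the probability that $k$ independent uniformly random vertices of $F$ are pairwise equal or adjacent. These vertices take exactly $j$ distinct values with probability at most $\binom{k}{k-j}(k/m)^{k-j}\le(k^2/m)^{k-j}$. Since $\binom k2-\binom j2\le(k-1)(k-j)$, we get
\[
\E X(F)\le\sum_{j=1}^k\left(\frac{k^2}m\right)^{k-j}p^{\binom j2}
\le p^{\binom k2}\sum_{j=1}^k\left(\frac{k^2l^{k-1}}m\right)^{k-j}\le2p^{\binom k2}.
\]
By Markov's inequality, some $F$ has $\alpha(F)<l$ and $X(F)\le4p^{\binom k2}$.

Now map $n$ vertices to $V(F)$ independently and uniformly, and join two of them if their images are equal or adjacent. The resulting blow-up has independence number less than $l$, and its expected number of $k$-cliques is $X(F)\binom nk$.
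\end{proof}

\section{The hard-core model and dependent random choice}\label{sec:tools}

Both proofs rest on one dichotomy. If all large subsets of neighborhoods are sparse, then a random independent set is large. If some large set is dense, then two cliques inside it can be joined into a bigger one. We prove a lemma for each alternative.

\subsection{Sparse neighborhoods}

The \emph{hard-core model} on a graph $H$ at fugacity $\lambda>0$ picks an independent set $I$ with probability $\lambda^{|I|}/Z_H(\lambda)$, where $Z_H(\lambda)=\sum_I\lambda^{|I|}$. Let $\mu_H(\lambda)$ be the expected size of $I$.

The idea of exposing a random independent set outside one neighborhood goes back to Shearer \cite{shearer95} and Alon \cite{alon}. We use it in the form given by Davies, Jenssen, Perkins and Roberts \cite{DJPR}, which is now known as local occupancy \cite{DKPS}.

\begin{lemma}\label{lem:mean}
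Let $H$ have $h$ vertices and density $d$. If $0<L\le\lambda h$ and $Ld\le1$, then
\[
\mu_H(\lambda)\ge\frac{L(1-Ld)}{1+\lambda}.
\]
\end{lemma}

\begin{proof}
The derivative of $\mu_H$ with respect to $\log\lambda$ is the variance of $|I|$, so $\mu_H$ is increasing. We may therefore work at the smaller fugacity $\lambda'=L/h$.

For each vertex $u$ we have $\P(u\in I)=\frac{\lambda'}{1+\lambda'}\P(I\cap N(u)=\emptyset)$. In particular $\P(u\in I)\le\lambda'$, and a union bound gives $\P(I\cap N(u)=\emptyset)\ge1-\lambda'|N(u)|$. Summing over $u$,
\[
\mu_H(\lambda')\ge\frac{\lambda'h-\lambda'^2dh^2}{1+\lambda'}=\frac{L(1-Ld)}{1+\lambda'}\ge\frac{L(1-Ld)}{1+\lambda}.\qedhere
\]
\end{proof}

In the next lemma the gain $L$ is essentially $\log(\Delta/s)$, where $s$ is the size above which subsets of neighborhoods are sparse. Very little sparsity is required.

\begin{lemma}\label{lem:sparse}
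Let $0<\eta\le\frac18$, and let $L,s,\Delta$ be positive reals with
\[
s\ge L/\eta\qquad\text{and}\qquad\Delta\ge2se^L/\eta .
\]
Let $G$ be a graph on $n$ vertices with maximum degree at most $\Delta$. Suppose that $d(U)\le\eta/L$ whenever $U$ is contained in the neighborhood of a vertex and $|U|\ge s$. Then
\[
\alpha(G)\ge(1-4\eta)\frac{nL}{\Delta}.
\]
\end{lemma}

\begin{proof}
Set $\lambda=L/s\le\eta$. Draw $I$ from the hard-core model on $G$ at fugacity $\lambda$, and independently draw a uniformly random vertex $v$. Writing $x=\E|I|/n$, we have
\[
\P(v\in I)=x\qquad\text{and}\qquad\E|I\cap N(v)|\le\Delta x .
\]

Condition on $v$ and on $J=I\setminus(N(v)\cup\{v\})$. Let $U$ be the set of neighbors of $v$ that have no neighbor in $J$, and let $Z=Z_{G[U]}(\lambda)\ge1$. The set $I\setminus J$ is either $\{v\}$ or an independent subset of $U$. Hence
\[
\P(v\in I\mid v,J)=\frac{\lambda}{\lambda+Z},\qquad
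\E\big[|I\cap N(v)|\bigm|v,J\big]=\frac{Z}{\lambda+Z}\,\mu_{G[U]}(\lambda).
\]
If $|U|<s$, then $Z\le(1+\lambda)^s\le e^L$, and the first quantity is at least $\lambda/(2e^L)$. If $|U|\ge s$, then $\lambda|U|\ge L$ and $Ld(U)\le\eta$. By Lemma \ref{lem:mean}, the second quantity is then at least $L(1-\eta)/(1+\lambda)^2\ge(1-\eta)^3L$.

Let $\pi$ be the probability that $|U|<s$. If $\pi\ge\eta$, then
\[
\Delta x\ge\frac{2se^L}{\eta}\cdot\frac{\eta\lambda}{2e^L}=L .
\]
If $\pi<\eta$, then $\Delta x\ge(1-\eta)^4L\ge(1-4\eta)L$. In both cases the lemma follows from $\alpha(G)\ge xn$.
\end{proof}

For example, in a triangle-free graph the density hypothesis always holds. Taking $s=L/\eta$ and $L=(1-o(1))\log\Delta$ recovers Shearer's bound $\alpha(G)\ge(1-o(1))n\log\Delta/\Delta$.

\subsection{Dense sets}

The second tool is a standard form of dependent random choice; see the survey of Fox and Sudakov \cite{FS}. Using it to join two cliques in a dense graph with small independence number is an idea from Ramsey--Tur\'an theory, due to Sudakov \cite{sudakov}.

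\begin{lemma}\label{lem:drc}
Let $H$ have $h$ vertices and density at least $q>0$. Let $a,m$ be positive integers and let $A\ge1$. Call an $a$-tuple of vertices \emph{bad} if it has fewer than $(q/A)^ah$ common neighbors. Then there is a set $W$ with $|W|\ge q^mh/2$ such that $W^a$ contains at most $2A^{-am}|W|^a$ bad tuples.
\end{lemma}

\begin{proof}
Let $W$ be the common neighborhood of $m$ independent uniformly random vertices, and let $B$ be the number of bad tuples in $W^a$. Put $M=(q^mh)^a$. By convexity, $\E|W|=\sum_u(|N(u)|/h)^m\ge q^mh$, and so $\E|W|^a\ge M$.

A bad tuple lies in $W^a$ with probability at most $(q/A)^{am}$, so $\E B\le A^{-am}M$. Some outcome therefore satisfies $|W|^a-\frac12A^{am}B\ge\frac12M$, which gives both conclusions.
\end{proof}

\section{The Ramsey problem}\label{sec:ramsey}

In this section we prove Theorem \ref{thm:ramsey}. Fix $0<\eta\le\frac1{32}$ with $(1-16\eta)^{-1}\le1+\eps$, and let $\delta=\eta^2/7$. We assume that $k\le l^\delta$ and that $l$ is large in terms of $\eta$. In particular,
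\begin{equation}\label{eq:small}
\frac{k\log l}{\eta}\le l^{\eta^2/6}.
\end{equation}
For $3\le j\le k$ write $a_j=\lfloor j/2\rfloor$ and $b_j=\lfloor(j-1)/2\rfloor$. Then $a_j+b_j=j-1$, $b_j\le a_j$ and $j\le4b_j$.

\subsection{Large subsets of neighborhoods are sparse}

\begin{lemma}\label{lem:join}
Let $3\le j\le k$, and let $H$ be a $K_{j-1}$-free graph with $\alpha(H)<l$ and at least $l^{a_j-1+\eta j}$ vertices. Then the density of $H$ is less than $l^{-\eta^2/6}$.
\end{lemma}

\begin{proof}
Suppose not. Write $a=a_j$ and let $h$ be the number of vertices, so $h\le l^j$ by \eqref{eq:ES}. Apply Lemma \ref{lem:drc} with
\[
q=l^{-\eta^2/6},\qquad A=l^\eta,\qquad m=\lceil2j/\eta\rceil\le3j/\eta .
\]
The resulting set has $|W|\ge l^{-\eta j/2}h/2\ge l^{a-1}$. The number of bad tuples in $W^a$ is at most $2l^{-2aj}h^a<1$, so there are none.

By \eqref{eq:ES}, $W$ contains an $a$-clique. As $2a\le j$, this clique has at least $(q/A)^ah\ge l^{-2\eta a}h\ge l^{a-1}$ common neighbors. By \eqref{eq:ES} again, these contain a $b_j$-clique. The two cliques together form a $K_{j-1}$, a contradiction.
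\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:ramsey}]
Define $M_2=l$ and
\[
M_j=\frac{l}{(1-16\eta)\,b_j\log l}\,M_{j-1}\qquad(3\le j\le k).
\]
We claim that every $K_j$-free graph $G$ with $\alpha(G)<l$ has fewer than $M_j$ vertices. This is clear for $j=2$.

Let $j\ge3$ and let $G$ have $n$ vertices. We apply Lemma \ref{lem:sparse} with
\[
\Delta=M_{j-1},\qquad s=l^{a_j-1+\eta j},\qquad L=(1-12\eta)\,b_j\log l .
\]
Neighborhoods in $G$ are $K_{j-1}$-free, so by induction the maximum degree is at most $\Delta$. By \eqref{eq:small} we have $L/\eta\le l^{\eta^2/6}\le s$. Lemma \ref{lem:join} therefore shows that every subset of a neighborhood with at least $s$ vertices has density at most $\eta/L$.

It remains to check that $\Delta\ge2se^L/\eta$. Since $j\le4b_j$, we have $L\le(b_j-3\eta j)\log l$. Hence
\[
\frac{2se^L}{\eta}\le\frac2\eta\,l^{\,j-2-2\eta j}\le l^{\,j-2-\eta j}\le\frac{l^{\,j-2}}{(k\log l)^{j-3}}\le\Delta .
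\]

Lemma \ref{lem:sparse} now gives
\[
l>\alpha(G)\ge(1-4\eta)(1-12\eta)\frac{n\,b_j\log l}{M_{j-1}},
\]
so $n<M_j$, as claimed.

Finally, $b_3b_4\cdots b_k=\lfloor\frac{k-1}2\rfloor!\,\lfloor\frac{k-2}2\rfloor!$, and $R(k,l)\le\lceil M_k\rceil\le(1+\eps)M_k$. The theorem follows.
\end{proof}

\section{The counting problem}\label{sec:count}

We now prove Theorem \ref{thm:count}. Two changes are needed. A dense set no longer gives a contradiction, so we show instead that it contains more cliques than the induction requires. Also, the density it is known to have may now be nearly as small as $l^{-1/2}$, so we join two cliques of very different sizes.

Fix $0<\eps<\frac12$ and set
\[
\beta=\frac{\eps^2}{100},\qquad c=\frac{\beta^2}{200}.
\]
Throughout this section $3\le k\le l^{1/2-\eps}$, and $l$ is large in terms of $\eps$ only. Define
\[
p_2=\frac{2c}l,\qquad p_i=\frac{c\,i\log l}{l}\quad(3\le i\le k),
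\]
so that
\begin{equation}\label{eq:p}
l^{-2}\le p_2\le p_3\le\dots\le p_k\le l^{-1/2}.
\end{equation}
For $1\le j\le k$ let
\[
N_j=\prod_{i=2}^jp_i^{-1}\qquad\text{and}\qquad D_j=\prod_{i=2}^jp_i^{\,i-1},
\]
where $N_1=D_1=1$. We shall prove the following by induction on $j$.

\begin{prop}\label{prop:count}
Let $1\le j\le k$. Every graph $G$ on $n\ge N_j$ vertices with $\alpha(G)<l$ satisfies $\kappa_j(G)\ge D_jn^j$.
\end{prop}

\subsection{Dense sets contain many cliques}

\begin{lemma}\label{lem:rich}
Let $2\le i<k$, and assume Proposition \ref{prop:count} for all $j<i$. Let $x\ge N_i$. Suppose that $H$ has $h\ge l^{-25ci}x$ vertices, density at least $q=1/(i\log l)$, and $\alpha(H)<l$. Then $\kappa_i(H)\ge4D_ix^i$.
\end{lemma}

\begin{proof}
\textbf{Case 1:} $i<1/\beta$.

The degrees of $H$ sum to at least $qh^2$, so at least $qh/2$ vertices have degree at least $qh/2$. For large $l$ we have $qh/2\ge\theta x$, where $\theta=l^{-26ci}$. Since $26ci^2\le\frac14$, \eqref{eq:p} gives
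\[
\theta\ge\theta^i\ge l^{-1/4}\ge4p_i .
\]
In particular $\theta x\ge p_iN_i=N_{i-1}$. We may thus apply Proposition \ref{prop:count} inside the neighborhoods of these vertices, obtaining
\[
\kappa_i(H)\ge\theta x\cdot D_{i-1}(\theta x)^{i-1}\ge4p_iD_{i-1}x^i\ge4D_ix^i .
\]

\textbf{Case 2:} $i\ge1/\beta$.

Let $a=\lfloor\beta i\rfloor$ and $b=i-a$, so that $\beta i/2\le a\le\beta i$ and $b\ge i/2$. As $25ci=\beta^2i/8$, we have
\begin{equation}\label{eq:h}
h\ge l^{-\beta a/4}x .
\end{equation}
Put $A=l^{\eps/2}$. Since $i\le l^{1/2-\eps}$,
\begin{equation}\label{eq:gain}
\frac{q}{Ap_i}=\frac{l^{1-\eps/2}}{c\,i^2(\log l)^2}\ge l^{\eps}.
\end{equation}

Apply Lemma \ref{lem:drc} with $m=\lceil4a/\eps\rceil\le5a/\eps$. Using $q\ge1/l$ and \eqref{eq:h}, we get a set $W$ with $|W|\ge l^{-6a/\eps}x$. By \eqref{eq:p} we have $x\ge N_i\ge l^{b/2}N_a\ge l^{i/4}N_a$. As $6a/\eps\le i/4$, it follows that $|W|\ge N_a$.

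Hence $W$ contains at least $D_a|W|^a$ ordered $a$-cliques, where $D_a\ge l^{-a(a-1)}$ by \eqref{eq:p}. At most $2l^{-2a^2}|W|^a\le\frac12D_a|W|^a$ of them are bad. The number that are not bad is therefore at least
\[
\tfrac12D_a|W|^a\ge l^{-a^2-6a^2/\eps}x^a\ge l^{-7a^2/\eps}x^a .
\]

By \eqref{eq:h} and \eqref{eq:gain}, each of these cliques has at least
\[
(q/A)^ah\ge l^{\eps a/2}p_i^{\,a}x
\]
common neighbors. This is at least $N_b$, since $p_i^{\,a}N_i\ge N_b$. Applying Proposition \ref{prop:count} in each common neighborhood gives
\[
\kappa_i(H)\ge l^{-7a^2/\eps}x^a\cdot D_b\big(l^{\eps a/2}p_i^{\,a}x\big)^b
=l^{\,\eps ab/2-7a^2/\eps}\,p_i^{\,ab}D_b\,x^i .
\]
The exponent of $l$ is at least $\eps ai(\frac14-\frac7{100})\ge\eps/6$, so this power of $l$ is at least $4$. Finally, $D_i=D_b\prod_{t=b+1}^ip_t^{\,t-1}\le p_i^{\,ab}D_b$. Thus $\kappa_i(H)\ge4D_ix^i$.
\end{proof}

\subsection{The induction}

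\begin{proof}[Proof of Proposition \ref{prop:count}]
The case $j=1$ is trivial. For $j=2$ we have $n\ge2l$, and Tur\'an's theorem gives $\kappa_2(G)\ge n(n/l-1)\ge n^2/(2l)\ge D_2n^2$.

Let $j\ge3$, and put $i=j-1$ and $x=p_jn\ge N_i$. Since $D_jn^j=nD_ix^i$, we must show that
\begin{equation}\label{eq:goal}
\kappa_j(G)=\sum_v\kappa_i(G[N(v)])\ge nD_ix^i .
\end{equation}
Set
\[
\Delta=2x,\qquad L=16p_jl=16cj\log l,\qquad s=\frac{\Delta e^{-L}}{16}.
\]
As $j\le3i/2$, we have $s\ge l^{-25ci}x$ and $1/(8L)\ge1/(i\log l)$. Also $x\ge l^{(i-1)/2}\ge l^{i/4}$ by \eqref{eq:p}, so $s\ge l^{i/5}\ge8L$.

Call a vertex \emph{large} if its degree exceeds $\Delta$. Call it \emph{rich} if its neighborhood contains a set $U$ with $|U|\ge s$ and $d(U)>1/(8L)$. By induction, a large vertex contributes at least $D_i(2x)^i\ge4D_ix^i$ to the sum in \eqref{eq:goal}. By Lemma \ref{lem:rich}, so does a rich vertex. We are therefore done if at least $n/4$ vertices are large or rich.

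Otherwise, let $G'$ be the subgraph induced by the remaining vertices, of which there are more than $n/4$. It satisfies the hypotheses of Lemma \ref{lem:sparse} with $\eta=\frac18$. Hence
\[
\alpha(G)\ge\alpha(G')\ge\frac12\cdot\frac n4\cdot\frac{L}{\Delta}=\frac n8\cdot\frac{16p_jl}{2p_jn}=l,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $C=c^{-2}$. Since $\binom{k+l-2}{k-1}\ge l^{k-1}/(k-1)!$ and $k\ge3$,
\[
N_k=\frac{l^{k-1}}{c^{k-1}\,k!\,(\log l)^{k-2}}\le\frac1k\left(\frac C{\log l}\right)^{k-2}\binom{k+l-2}{k-1}.
\]
Proposition \ref{prop:count} gives $R(k,l)\le\lceil N_k\rceil\le2N_k$, which proves \eqref{eq:threshold}.

For $n\ge N_k$ it also gives $f(n,k,l)\ge D_kn^k/k!\ge D_k\binom nk$, where
\[
D_k=\frac1{\log l}\left(\frac{c\log l}{l}\right)^{\binom k2}\prod_{i=2}^ki^{\,i-1}.
\]
Give each $i\in\{2,\dots,k\}$ the weight $i-1$. The weighted geometric mean of these numbers is at least their weighted harmonic mean, which is at least $\binom k2/(k-1)=k/2$. The last product is thus at least $(k/2)^{\binom k2}$, and the lower bound follows. The upper bound follows from Proposition \ref{prop:upper}.
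\end{proof}

\section{Concluding remarks}\label{sec:concluding}

Our results do not give the exact value of any new $c_{k,l}$, and for $k=3$ and $k=4$ Theorem \ref{thm:ramsey} only recovers \eqref{eq:LRZ}. We describe the two places where the method stops.

The first is the size threshold in Lemma \ref{lem:join}, which is essentially best possible for fixed $j\ge4$. By \cite{bradac} (trivially if $a_j=2$), there are $K_{a_j}$-free graphs on $l^{a_j-1-o(1)}$ vertices with independence number less than $l$. The join of two copies is $K_{j-1}$-free and has density at least $\frac12$. A recent preprint \cite{OAI2} proves the conjecture of Ajtai, Erd\H{o}s, Koml\'os and Szemer\'edi that $K_k$-free graphs of average degree $d$ have independent sets of size $\gamma_kn\log d/d$, for some $\gamma_k>0$. If one could take $\gamma_k=1-o(1)$ as $d\to\infty$, the induction of Section \ref{sec:ramsey} would give the constant $1/(k-2)!$ for fixed $k$. This is smaller than ours by a factor of at most $2^k$.

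The second is the range of $k$. Lemma \ref{lem:sparse} needs densities below $1/L$, where $L$ is of order $k\log l$. The graphs in question are expected to have density of order $k\log l/l$, and the two requirements conflict when $k$ is near $\sqrt l$. It would be very interesting to decide whether there is an absolute constant $C$ such that
\[
R(k,l)\le\left(\frac{C}{\log(l/k)}\right)^{k-2}\binom{k+l-2}{k-1}
\]
for all $3\le k\le l/2$.

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, A note on Ramsey numbers, \emph{J. Combin. Theory Ser. A} 29 (1980), 354--360.

\bibitem{alon} N. Alon, Independence numbers of locally sparse graphs and a Ramsey type problem, \emph{Random Structures Algorithms} 9 (1996), 271--278.

\bibitem{BP} L. Bodn\'ar and O. Pikhurko, On problems of Erd\H{o}s and Baumann--Briggs on minimising the density of $s$-cliques in graphs with forbidden subgraphs, arXiv:2602.17412.

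\bibitem{BM} T. Bohman and D. Mubayi, Independence number of graphs with a prescribed number of cliques, arXiv:1801.01091.

\bibitem{bradac} D. Brada\v{c}, Off-diagonal Ramsey numbers, arXiv:2605.28793.

\bibitem{CGMS} M. Campos, S. Griffiths, R. Morris and J. Sahasrabudhe, An exponential improvement for diagonal Ramsey, arXiv:2303.09521.

\bibitem{chen} K. Chen, A note on the logarithmic exponent of Ramsey number $r(4,t)$, arXiv:2610.15293.

\bibitem{DHMNS} S. Das, H. Huang, J. Ma, H. Naves and B. Sudakov, A problem of Erd\H{o}s on the minimum number of $k$-cliques, \emph{J. Combin. Theory Ser. B} 103 (2013), 344--373.

\bibitem{DJPR} E. Davies, M. Jenssen, W. Perkins and B. Roberts, On the average size of independent sets in triangle-free graphs, \emph{Proc. Amer. Math. Soc.} 146 (2018), 111--124.

\bibitem{DKPS} E. Davies, R. J. Kang, F. Pirot and J.-S. Sereni, Graph structure via local occupancy, preprint (2020).

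\bibitem{erdos} P. Erd\H{o}s, On the number of complete subgraphs contained in certain graphs, \emph{Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.} 7 (1962), 459--464.

\bibitem{ES} P. Erd\H{o}s and G. Szekeres, A combinatorial problem in geometry, \emph{Compositio Math.} 2 (1935), 463--470.

\bibitem{FS} J. Fox and B. Sudakov, Dependent random choice, \emph{Random Structures Algorithms} 38 (2011), 68--99.

\bibitem{GNNW} P. Gupta, N. Ndiaye, S. Norin and L. Wei, Optimizing the CGMS upper bound on Ramsey numbers, preprint (2024).

\bibitem{kim} J. H. Kim, The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$, \emph{Random Structures Algorithms} 7 (1995), 173--207.

\bibitem{LRZ} Y. Li, C. C. Rousseau and W. Zang, Asymptotic upper bounds for Ramsey functions, \emph{Graphs Combin.} 17 (2001), 123--128.

\bibitem{LZ} Q. Lin and Q. Zhang, The logarithmic exponent of the Ramsey number $r(4,t)$, arXiv:2610.17891.

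\bibitem{lorden} G. Lorden, Blue-empty chromatic graphs, \emph{Amer. Math. Monthly} 69 (1962), 114--120.

\bibitem{MV} S. Mattheus and J. Verstra\"ete, The asymptotics of $r(4,t)$, \emph{Ann. of Math.} 199 (2024), 919--941.

\bibitem{morris} R. Morris, Some recent results in Ramsey theory, arXiv:2601.05221.

\bibitem{nikiforov} V. Nikiforov, On the minimum number of $k$-cliques in graphs with restricted independence number, \emph{Combin. Probab. Comput.} 10 (2001), 361--366.

\bibitem{OAI1} OpenAI, The sharp logarithmic exponent of $r(5,t)$, and Sharp logarithmic exponents for fixed off-diagonal Ramsey numbers, preprints (2026), \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI, A logarithmic independence bound for clique-free graphs, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{PPSS} O. Parczyk, S. Pokutta, C. Spiegel and T. Szab\'o, New Ramsey multiplicity bounds and search heuristics, arXiv:2206.04036.

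\bibitem{PV} O. Pikhurko and E. R. Vaughan, Minimum number of $k$-cliques in graphs with bounded independence number, \emph{Combin. Probab. Comput.} 22 (2013), 910--934.

\bibitem{post} L. Post, Counting cliques in graphs with small independence number, arXiv:2608.02279.

\bibitem{sawin} W. Sawin, An improved lower bound for multicolor Ramsey numbers and a problem of Erd\H{o}s, \emph{J. Combin. Theory Ser. A} 188 (2022), 105579.

\bibitem{shearer83} J. B. Shearer, A note on the independence number of triangle-free graphs, \emph{Discrete Math.} 46 (1983), 83--87.

\bibitem{shearer95} J. B. Shearer, On the independence number of sparse graphs, \emph{Random Structures Algorithms} 7 (1995), 269--271.

\bibitem{sudakov} B. Sudakov, A few remarks on Ramsey--Tur\'an-type problems, \emph{J. Combin. Theory Ser. B} 88 (2003), 99--106.

\end{thebibliography}

\end{document}
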